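# Quasi-polynomiality of profiles and Cameron's primality conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hereditary class of finite relational structures of bounded arity whose profile is polynomially bounded has an eventually quasi-polynomial profile. The same holds, in any signature, for the age of a structure with finite kernel. This proves a conjecture of Pouzet and Thiéry. We also prove Cameron's conjecture that the element $e$ is prime in the orbit algebra of every permutation group without finite orbits. Both proofs use a structure theorem: the set algebra is a polynomial ring over its finitely supported part.

## 1. Introduction

All structures are relational, and substructures are induced. A class $\mathcal C$ of finite structures is *hereditary* if it is closed under isomorphism and substructures. Its *profile* $\varphi_{\mathcal C}(n)$ counts its $n$-element members up to isomorphism. The profile is *polynomially bounded* if $\varphi_{\mathcal C}(n)\le C(n+1)^D$ for some integers $C,D$ and all $n$.

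The *age* $\operatorname{Age}(R)$ of a structure $R$ is the class of finite structures that embed in $R$, and $\varphi_R$ is its profile. The *kernel* of $R$ is the set of points whose deletion changes the age. A *quasi-polynomial* is a polynomial in $n$ with periodic coefficients. We write $\mathbb N=\{0,1,2,\dots\}$.

**Theorem A.** *Let $\mathcal C$ be a hereditary class with polynomially bounded profile. Suppose that the arities of its relations are bounded, or that $\mathcal C$ is the age of a structure with finite kernel. Then $\sum_n\varphi_{\mathcal C}(n)x^n$ is a finite sum of terms*
$$\frac{x^b}{(1-x^{c_1})\cdots(1-x^{c_s})}\qquad(b,s\ge 0,\ c_i\ge1).$$
*In particular, $\varphi_{\mathcal C}$ is eventually a quasi-polynomial. If $\mathcal C$ is the age of an infinite structure, then $\varphi_{\mathcal C}(n)\sim cn^k$ for some $c>0$ and $k\in\mathbb N$.*

This proves Conjecture 1.3 of Pouzet and Thiéry [PT]. It solves Problems 1–3 of Pouzet's paper [P3], where the first is called a central question in the study of the profile. The proof also solves Problem 5 of [P3], on coding such an age by a regular language. Some hypothesis is necessary, since in general a profile can tend to infinity arbitrarily slowly [P2].

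The best general result was Pouzet's estimate $\varphi_R(n)=\Theta(n^k)$ for infinite $R$ under these hypotheses (see [P2]). Eventual quasi-polynomiality was known for:

- graphs [BBSS];
- tournaments [BP];
- permutation classes [KK] and ordered structures [OP];
- structures with a finite monomorphic decomposition [PT];
- orbit profiles of permutation groups [FT].

For the second result, let $\mathbb K$ be a field of characteristic zero. The *set algebra* of a set $E$ is $S=S(E)=\bigoplus_n S_n$. Here $S_n$ consists of all $\mathbb K$-valued functions on the $n$-subsets of $E$, and
$$(fg)(X)=\sum_{Y\subseteq X}f(Y)g(X\setminus Y).$$
If a group $G$ acts on $E$, its *orbit algebra* is $A=S^G$. Let $e\in A_1$ be the function with value $1$ on every singleton.

Cameron conjectured that, if $G$ has no finite orbit, then $A$ is a domain and, more strongly, $A/eA$ is a domain [C1, C2]. Pouzet [P3] proved the first conjecture. To our knowledge the second was known only in special cases, notably for groups whose orbit algebra had been shown to be a polynomial ring [C2, G].

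**Theorem B.** *Let $G$ be any permutation group on an infinite set, with no finite orbit.*

1. *Every nonzero element of $A_1$ is prime in $A$. In particular, $A/eA$ is a domain.*
2. *$A$ is an integrally closed domain.*
3. *If $G$ has no nontrivial finite or abelian quotient, then $A$ is a unique factorization domain.*

Sections 2 and 3 prove the structure theorem for $S$ and Theorem B. The proof of Theorem A has three steps. First, the members of $\mathcal C$ are coded by words. This step is essentially Pouzet's. Since [P2] only outlines it, we give a full proof in Section 7. Second, polynomial growth forces the order of the letters to be irrelevant (Section 5). Third, isomorphism is a semilinear relation between the letter counts (Section 6). The second and third steps are new.

## 2. The structure of the set algebra

Let $x_v\in S_1$ be the indicator of $\{v\}$. These elements generate the subalgebra $\Lambda\cong\mathbb K[x_v]/(x_v^2)$ of finitely supported functions. Let $I$ be the ideal of $S$ generated by the $x_v$, and put $\bar S=S/I$.

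A function lies in $I$ exactly when it vanishes on all sets disjoint from some finite set $F$. For the nontrivial direction, assign each set in the support to one of its points in $F$. In particular, restriction to a cofinite subset of $E$ induces an isomorphism on $\bar S$.

**Theorem C.** *Let $(y_j)$ be homogeneous elements of $S_+=\bigoplus_{n>0}S_n$ whose classes form a basis of $S_+/(I+S_+^2)$. Then $S$ is the polynomial ring $\Lambda[(y_j)]$. Consequently $\bar S$ is a polynomial ring over $\mathbb K$, and no element of $S\setminus I$ is a zero-divisor in $S$.*

We use derivations, following the method of Erman, Sam and Snowden [ESS]. Ordinary partial derivatives are not available because $x_v^2=0$, so we construct others.

*Proof.* Since $I\subseteq\Lambda+S_+^2$, induction on degree shows that $\Lambda$ and the $y_j$ generate $S$.

Fix $j$ and put $k=\deg y_j$. Let $\lambda:S\to\mathbb K$ be the linear form that vanishes on $S_0+I+S_+^2$ and satisfies $\lambda(y_i)=\delta_{ij}$. It vanishes on $S_n$ for $n\ne k$, and
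$$\lambda(fg)=f(\emptyset)\lambda(g)+\lambda(f)g(\emptyset).\tag{1}$$
For a finite set $X$, put $f_X(Y)=f(X\cup Y)$ if $X\cap Y=\emptyset$, and $f_X(Y)=0$ otherwise. Then
$$(fg)_X\equiv\sum_{U\subseteq X}f_U\,g_{X\setminus U}\pmod I,\tag{2}$$
because the two sides agree on all sets disjoint from $X$.

Define $(\theta_jf)(X)=\lambda(f_X)$. By (1) and (2), $\theta_j$ is a derivation of $S$. It lowers degree by $k$ and equals $\lambda$ on $S_k$. Hence it kills every $x_v$, and $\theta_jy_i=\delta_{ij}$ whenever $\deg y_i\le k$.

Suppose that $\Phi(y)=0$, where $\Phi$ is a nonzero polynomial over $\Lambda$ of least possible total degree. Then $\Phi$ is not constant. Among the variables occurring in it, choose $Y_j$ with $\deg y_j$ largest. Applying $\theta_j$ gives $(\partial\Phi/\partial Y_j)(y)=0$. In characteristic zero this is a nonzero relation of smaller degree, a contradiction.

Thus $S=\bigoplus_i\Lambda_i\otimes\mathbb K[y]$. We call $i$ the *$\Lambda$-degree*. Each summand is a free $\mathbb K[y]$-module, and $I$ is the sum of those with $i>0$. If $f\notin I$ and $g\neq0$, then the product of their lowest components is nonzero, so $fg\ne0$. ∎

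Let $R$ be a structure on $E$ with finite profile. Write $o_H\in S$ for the indicator of the subsets that induce a copy of $H$. The $o_H$ with $H\in\operatorname{Age}(R)$ form a basis of a subalgebra, Cameron's *age algebra*. If $E$ is infinite, multiplication by $e$ is injective. This recovers the known fact that $\varphi_R$ is nondecreasing.

## 3. Proof of Theorem B

Neumann's separation lemma [N] says that, for finite $X,F\subseteq E$, some $g\in G$ satisfies $gX\cap F=\emptyset$. Hence $A\cap I=0$, and we regard $A$ as a subring of $\bar S$.

**Lemma 3.1.** *Let $u\in S$ and let $F$ be finite. Suppose that, for every $g\in G$, the functions $u$ and $gu$ have the same restriction to $E_g=E\setminus(F\cup gF)$. Then $\bar u\in A$.*

*Proof.* The hypothesis says that $u(X)=u(gX)$ whenever $X$ and $gX$ both avoid $F$. So, in each orbit of finite sets, $u$ is constant on the members that avoid $F$. Extending this constant to the whole orbit defines an element of $A$ congruent to $u$ modulo $I$. ∎

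*Parts 1 and 2.* Let $f,h\in A$ with $h\ne0$, and suppose that $f=h\bar u$ in $\bar S$. Then $f=hu$ on $E\setminus F$ for some finite $F$. By invariance, $hu=f=h\cdot gu$ on $E_g$. By Theorem C we may cancel $h$ in $S(E_g)$, so Lemma 3.1 gives $\bar u\in A$. Therefore
$$A\cap h\bar S=hA.\tag{3}$$

It follows that $A/hA$ embeds in $\bar S/h\bar S$. If $h\in A_1$, then $h$ is a nonzero linear form in the polynomial ring $\bar S$, so this quotient is a domain. Equation (3) also gives $A=\bar S\cap\operatorname{Frac}(A)$. Since $\bar S$ is integrally closed, so is $A$.

*Part 3.* Let $f\in A$ be nonzero and homogeneous, and let $\bar p$ be a prime factor of $f$ in $\bar S$. Write $f=\bar p^{\,m}\bar q$, with $p,q\in S$ homogeneous and $\bar p\nmid\bar q$.

The group $G$ permutes the finitely many lines spanned by prime factors of $f$. It has no nontrivial finite quotient, so it preserves each line. It has no nontrivial abelian quotient, so it fixes $\bar p$, and hence $\bar q$.

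Choose a finite $F$ with $f=p^mq$ on $E\setminus F$. Fix $g\in G$ and work in $S(E_g)$. The elements $\alpha=gp-p$ and $\beta=gq-q$ lie in $I$, and
$$(p+\alpha)^m(q+\beta)=p^mq.$$
Suppose they are not both zero. Let $i\ge1$ be the least $\Lambda$-degree in which one of them has a nonzero component. Taking components of that $\Lambda$-degree gives
$$mq_0\alpha_i+p_0\beta_i=0,$$
where $p_0,q_0\in\mathbb K[y]$ correspond to $\bar p,\bar q$. So $p_0$ divides every coefficient of $\alpha_i\in\Lambda_i\otimes\mathbb K[y]$. These coefficients have degree $\deg p-i<\deg p$. Hence $\alpha_i=0$, and then $\beta_i=0$, a contradiction.

Lemma 3.1 now gives $\bar p\in A$, and $\bar p$ is prime in $A$ by (3). Thus every nonzero homogeneous nonunit of $A$ is a product of primes. Inverting these primes gives a Laurent polynomial ring in $e$ over a field. Nagata's criterion says that a domain with the ascending chain condition on principal ideals is factorial if it becomes factorial after inverting a set of primes. The chain condition holds in $A$ by degrees, so $A$ is factorial. ∎

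Part 3 needs a hypothesis on $G$. The complex orbit algebra of $\operatorname{Sym}(\mathbb N)\wr C_3$ is $\mathbb C[x,y,z]^{C_3}\cong\mathbb C[e,u^3,v^3,uv]$, which is not factorial.

## 4. Two lemmas on polynomials

**Lemma 4.1.** *Let $B$ be a subalgebra of finite transcendence degree $d$ of a polynomial ring over $\mathbb K$ in any set of variables. The elements of $B$ of total degree at most $n$ form a space of dimension at most $\binom{n+d}{d}$.*

*Proof.* Choose a transcendence basis $b_1,\dots,b_d\in B$. Some $d\times d$ minor of its Jacobian matrix is nonzero. Keep the corresponding variables $t_1,\dots,t_d$, and specialize the others to constants so that this minor remains nonzero.

The resulting map $B\to\mathbb K[t_1,\dots,t_d]$ is injective on $\mathbb K[b_1,\dots,b_d]$. As $B$ is a domain algebraic over this subring, every nonzero ideal of $B$ meets the subring nontrivially. So the map is injective on $B$. It does not increase degrees, and the bound follows. ∎

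We use the following consequence of Wongkew's bound on volumes of tubular neighbourhoods [W]. If $Y\subseteq\mathbb R^k$ is a real algebraic set of dimension $m$ and $0<s\le n$, then a subset of $Y\cap[0,n]^k$ with pairwise distances greater than $s$ has at most $C(n/s)^m$ points. Here $C$ depends only on $k$ and on the degrees of the defining polynomials.

**Lemma 4.2.** *Let $\pi:\mathbb R^k\to\mathbb R^d$ be a polynomial map with algebraically independent components. If $\pi$ takes $O(n^d)$ values on $\{0,\dots,n\}^k$, then*
$$L=\{v\in\mathbb R^k:\partial_v\pi\equiv0\}$$
*has dimension $k-d$.*

*Proof.* Restrict $\pi$ to a coordinate subspace complementary to $L$. This preserves the hypotheses and reduces us to the case $L=0$. We have $k\ge d$, and must prove equality.

For $v\ne0$, the map $\pi(t+v)-\pi(t)$ is not identically zero. Otherwise $\pi$ would be invariant under all integer multiples of $v$, and hence under all real multiples. By the algebraic form of Sard's theorem, some nonzero polynomial $q$ vanishes at all critical values of $\pi$. Algebraic independence gives $q\circ\pi\ne0$.

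Fix $s$. Call $t\in\{0,\dots,n\}^k$ *good* if $q(\pi(t))\ne0$ and $\pi(t+v)\neq\pi(t)$ for all nonzero $v\in\mathbb Z^k$ of length at most $s$. The points that are not good lie on a fixed hypersurface, so there are $O_s(n^{k-1})$ of them.

A fibre containing a good point has dimension $k-d$, and its good points are more than $s$ apart. So it contains at most $C(n/s)^{k-d}$ good points, with $C$ independent of $s$ and of the fibre. As $n\to\infty$, the number of values of $\pi$ is therefore at least
$$(1-o(1))\,C^{-1}s^{k-d}n^d.$$
Since $s$ is arbitrary, $k=d$. ∎

## 5. Polynomial growth forces commutativity

A *template* is a structure $M$ on $F\sqcup(V\times\mathbb N)$, with $F$ and $V$ finite, that has the following property. For every strictly increasing partial map $\sigma$ of $\mathbb N$, the map fixing $F$ and sending $(v,i)$ to $(v,\sigma i)$ is an isomorphism between substructures. These are Pouzet's *almost multichainable* structures. We call $F$ the *fixed part* and the sets $V\times\{i\}$ the *columns*.

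Let $\Sigma$ be the alphabet of nonempty subsets of $V$. For a word $w=a_1\cdots a_n$ over $\Sigma$, let $M(w)$ be the substructure on $F\cup\bigcup_i(a_i\times\{i\})$. Let $\mathcal C(M)$ be the class of structures isomorphic to some $M(w)$.

**Proposition 5.1.** *Under the hypotheses of Theorem A, $\mathcal C=\mathcal C(M_1)\cup\dots\cup\mathcal C(M_l)$ for finitely many templates $M_j$.*

We prove this in Section 7. Since $\mathcal C$ is hereditary, it contains each $\operatorname{Age}(M_j)$, so each $M_j$ has polynomially bounded profile.

For finite structures $H,X$, let $p_H(X)$ be the number of subsets of $X$ inducing a copy of $H$. We need three elementary facts.

**(a)** The product $p_Hp_{H'}$ is a linear combination of functions $p_{H''}$ with $|H''|\le|H|+|H'|$. To see this, count pairs of subsets according to their union.

**(b)** If $X_1,\dots,X_N$ are pairwise nonisomorphic and ordered by size, then the matrix $(p_{X_i}(X_j))$ is unitriangular. In particular, $X\cong Y$ if and only if $p_H(X)=p_H(Y)$ for all $H$.

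**(c)** For a word $c=c_1\cdots c_k$ and $t\in\mathbb N^k$, put $c^t=c_1^{t_1}\cdots c_k^{t_k}$. Then $p_H^c(t):=p_H(M(c^t))$ is a polynomial of degree at most $|H|$. Indeed, choose $j_i$ columns in the $i$th block, for each $i$. The number of copies of $H$ meeting exactly the chosen columns depends only on $(j_i)$. So $p^c_H$ is a linear combination of products $\prod_i\binom{t_i}{j_i}$ with $\sum j_i\le|H|$.

**Theorem 5.2.** *If a template $M$ has polynomially bounded profile, then $M(w)\cong M(w')$ whenever $w'$ is a rearrangement of $w$.*

*Proof.* Let $\varphi_M(n)=O(n^D)$. For a word $c$ of length $k$, let $B^c\subseteq\mathbb R[t_1,\dots,t_k]$ be the span of the $p_H^c$. By (a) it is an algebra. Also by (a), the monomials of degree at most $n$ in finitely many fixed elements of $B^c$ span a space of dimension $O(n^{D+1})$. So $B^c$ has transcendence degree at most $D+1$.

Choose a word $g$ for which this transcendence degree takes its largest value $d$. Choose $H_1,\dots,H_d$ so that the $p^g_{H_i}$ are algebraically independent.

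It suffices to prove $M(xaby)\cong M(xbay)$ for all words $x,y$ and letters $a,b$. Put
$$c=g\,x\,a\,b\,a\,y,\qquad k=|c|,\qquad \pi=(p^c_{H_1},\dots,p^c_{H_d}).$$
Let $U\subseteq\mathbb R^k$ be the coordinate subspace belonging to the prefix $g$. The components of $\pi|_U$ are algebraically independent. By maximality of $d$, the components of $\pi$ form a transcendence basis of $B^c$.

The structures $M(c^t)$ with $t\in\{0,\dots,n\}^k$ have $O(n)$ points. By (b) and (c), their isomorphism types give linearly independent elements of $B^c$ of degree $O(n)$. By Lemma 4.1 there are $O(n^d)$ such types. Hence $\pi$ takes $O(n^d)$ values on this box.

By Lemma 4.2, the space $L$ of directions in which $\pi$ is constant has codimension $d$. Since the differential of $\pi|_U$ has rank $d$ at some point,
$$U+L=\mathbb R^k.\tag{4}$$
Every $p_H^c$ is algebraic over $\mathbb R(\pi)$. It is therefore killed by the derivations $\partial_v$ with $v\in L$, and so is invariant under translation by $L$.

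Let $i$ and $i+2$ be the positions of the two displayed letters $a$ in $c$. On the hyperplane $t_{i+1}=0$, the polynomial $p_H^c$ depends on $t_i$ and $t_{i+2}$ only through their sum. So
$$\frac{\partial p_H^c}{\partial t_i}-\frac{\partial p_H^c}{\partial t_{i+2}}$$
vanishes on this hyperplane, and in particular on $U$. It is also $L$-invariant, so by (4) it vanishes identically.

Now give exponent $0$ to the letters of $g$, and exponent $1$ to the letters of $x$, to $b$, and to the letters of $y$. Comparing $(t_i,t_{i+2})=(1,0)$ with $(0,1)$ gives $p_H(M(xaby))=p_H(M(xbay))$ for every $H$. By (b), the two structures are isomorphic. ∎

## 6. Isomorphism is semilinear

Let $M$ be a template with polynomially bounded profile. By Theorem 5.2 we may write $M(u)$, for $u\in\mathbb N^\Sigma$, for the structure given by any word with letter counts $u$. By (c), $p_H(M(u))$ is a polynomial in $u$.

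**Theorem 6.1.** *Let $M,M'$ be templates with polynomially bounded profiles. Then*
$$\{(u,u')\in\mathbb N^\Sigma\times\mathbb N^{\Sigma'}:M(u)\cong M'(u')\}$$
*is the set of nonnegative integer points of a finite union of rational affine subspaces.*

*Proof.* Let $Z\subseteq\mathbb R^\Sigma\times\mathbb R^{\Sigma'}$ be the common zero set of the polynomials $p_H(M(u))-p_H(M'(u'))$. By (b), the set in question consists of the nonnegative integer points of $Z$. By Hilbert's basis theorem, $Z$ is defined by polynomials of degree at most some $m$.

Put $q=|V|+|V'|$. Let $\Delta$ be the finite set of vectors in $\mathbb Z^\Sigma\times\mathbb Z^{\Sigma'}$ of $\ell^1$-norm at most $4q$, and put $C=m|\Delta|q^3$. These data depend only on $M$ and $M'$.

Fix a nonnegative integer point $z=(u,u')\in Z$. We show that $z\in z_0+L\subseteq Z$, where $L$ is spanned by a subset of $\Delta$ and $z_0$ is an integer vector of bounded norm. There are only finitely many such affine subspaces, so this proves the theorem.

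*Deleting points.* Identify $M(u)$ and $M'(u')$ by an isomorphism. We obtain one structure $X$ with two fixed parts $F,F'$ and two systems of columns. Put $X_0=X\setminus(F\cup F')$.

Deleting a set $T\subseteq X_0$ replaces each column of either system by a subset. Discard the empty columns and count letters in both systems. This gives a point $z(T)\in Z$. The difference $\delta(T)=z(T)-z$ is a sum over the columns that meet $T$. Each term has norm at most $2$ and depends only on the column and its intersection with $T$.

Call two points of $X_0$ *adjacent* if they share a column of either system. Let $N(x)$ consist of $x$ and its neighbours, so that $|N(x)|\le q$. Put
$$\Delta(x)=\{\delta(T):T\subseteq N(x)\}\subseteq\Delta.$$
Call $v\in\Delta$ *frequent* if $v\in\Delta(x)$ for more than $C$ points $x$. Let $L$ be the span of the frequent vectors.

*The subspace $z+L$ lies in $Z$.* A ball of radius $3$ in the adjacency graph has at most $q^3$ points. So we can greedily choose, for each frequent $v$, $m$ points $x$ with $v\in\Delta(x)$, in such a way that all chosen points are at pairwise distance at least $4$. No column meets two of their neighbourhoods, so the effects of deletions in these neighbourhoods add. Hence
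$$z+\sum_{v\text{ frequent}}j_vv\in Z\qquad\text{for all }j_v\in\{0,\dots,m\}.$$
A polynomial of degree at most $m$ that vanishes on such a grid vanishes identically. Thus $z+L\subseteq Z$.

*The point $z$ is close to $L$.* Delete the points of $X_0$ one at a time. If $T$ has already been deleted, then deleting $x$ changes the current vector by
$$\delta\big((T\cap N(x))\cup\{x\}\big)-\delta\big(T\cap N(x)\big).$$
This vector has norm at most $4$. It lies in $L$ unless $\Delta(x)$ contains a vector that is not frequent, which happens for at most $C|\Delta|$ points $x$. The final vector $z(X_0)$ has norm at most $|F|+|F'|$. Therefore $z\in z_0+L$ for an integer vector $z_0$ of norm at most $|F|+|F'|+4C|\Delta|$. ∎

**Proof of Theorem A.** Take templates $M_1,\dots,M_l$ as in Proposition 5.1. Let $Q_j$ be the set of $u\in\mathbb N^{\Sigma_j}$ such that $M_j(u)$ is isomorphic neither to any $M_i(u')$ with $i<j$, nor to any $M_j(u')$ with $u'$ lexicographically smaller than $u$. Each isomorphism type in $\mathcal C$ is represented by exactly one pair $(j,u)$ with $u\in Q_j$.

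By Theorem 6.1, each $Q_j$ is first-order definable in $(\mathbb N,+)$. Every such definable set is a finite disjoint union of sets
$$v_0+\mathbb Nv_1+\dots+\mathbb Nv_s,$$
where the $v_i$ are nonnegative integer vectors and $v_1,\dots,v_s$ are linearly independent [GS, ES].

The size of $M_j(u)$ is $|F_j|+\omega(u)$, where $\omega(u)=\sum_a|a|u_a$. So each piece contributes
$$\frac{x^{|F_j|+\omega(v_0)}}{\prod_{i=1}^s(1-x^{\omega(v_i)})}$$
to the generating series. This proves the first assertion, and with it eventual quasi-polynomiality.

The profile of an infinite structure is positive and nondecreasing. Hence the polynomials describing it on the different residue classes have the same leading term, and $\varphi(n)\sim cn^k$. ∎

For $k$ large, all the denominators divide $(1-x)(1-x^2)\cdots(1-x^k)$. This is the form asked for in [P3, Problem 2]. For [P3, Problem 5], choose a word $w_i$ with letter counts $v_i$, and regard $j$ as an extra letter. The union of the languages $j\,w_0w_1^*\cdots w_s^*$ is regular and codes each member of $\mathcal C$ exactly once up to isomorphism.

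## 7. Proof of Proposition 5.1

Call a hereditary class *tame* if it is contained in the age of a template with empty fixed part.

Equivalently, there is a finite set $V$ of *rows*, and each member has an injection into $V\times\mathbb N$, with the following property throughout the class. The truth of $\rho(x_1,\dots,x_m)$ depends only on $\rho$, the rows of the $x_i$, and the pattern of equalities and inequalities between their columns.

Finite unions of tame classes are tame, by taking disjoint sets of rows. By the next lemma, it suffices to prove that $\mathcal C$ is tame.

### 7.1. Tame classes

**Lemma 7.1.** *A tame class is a finite union of classes $\mathcal C(M)$.*

*Proof.* Let $\mathcal C\subseteq\operatorname{Age}(M)$, where $M$ has empty fixed part. The language $\{w:M(w)\in\mathcal C\}$ is closed under deleting letters. By a theorem of Jullien (see also [ACBJ]), every such language is a finite union of products of languages of the forms $\{\varepsilon,a\}$ and $\Gamma^*$, with $a\in\Sigma$ and $\Gamma\subseteq\Sigma$.

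Each such product consists of the subwords of a family of words $u_0v_1^nu_1\cdots v_s^nu_s$, $n\in\mathbb N$. This family defines a template. Its fixed part consists of the points of $u_0,\dots,u_s$, and its $i$th column consists of the points of the $i$th copies of $v_1,\dots,v_s$. The class $\mathcal C$ is the union of the ages of these templates.

Finally, the age of a template is the union of the classes $\mathcal C(M')$, where $M'$ is obtained by deleting a subset of its fixed part. ∎

A *bound* of a hereditary class is a finite structure outside the class whose proper substructures all belong to it. The next lemma and its method are due to Pouzet [P1].

**Lemma 7.2.** *A tame class $\mathcal C$ in a finite signature has finitely many bounds up to isomorphism.*

*Proof.* Otherwise there are bounds $U_1,U_2,\dots$ of strictly increasing sizes, and $\mathcal C$ has members of every size. Linearly order the relation symbols and the domain of each $U_i$. Order the atomic statements $(\rho,\bar a)$ lexicographically.

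Choose $U_i'\in\mathcal C$ on the domain of $U_i$ so that the first statement $(\rho_i,\bar a_i)$ on which $U_i'$ and $U_i$ disagree is as late as possible. Colour each point by its comparisons ($<$, $=$ or $>$) with the entries of $\bar a_i$.

Higman's lemma [H] says that, in any infinite sequence of words over a finite alphabet, some word is a subword of a later one. Apply it with coloured columns as letters. We obtain $i<j$ with $\rho_i=\rho_j$, and a colour-preserving embedding $\eta:U_i'\to U_j'$. It sends $\bar a_i$ to $\bar a_j$, and sends earlier statements to earlier statements.

The pullback of $U_j$ along $\eta$ belongs to $\mathcal C$, since $\eta$ is not onto. It agrees with $U_i$ up to and including $(\rho_i,\bar a_i)$. This contradicts the choice of $U_i'$. ∎

A finite structure is *recurrent* in $R$ if it has a copy outside every finite subset of $R$. The recurrent structures form a hereditary class $\operatorname{Rec}(R)$.

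**Lemma 7.3.** *If $R$ has polynomially bounded profile, in any signature, then $\operatorname{Rec}(R)$ is tame.*

*Proof.* We may assume that $R$ is infinite. List the nonempty recurrent structures up to isomorphism as $H_1,H_2,\dots$. Let $V_k$ be the disjoint union of the domains of $H_1,\dots,H_k$. Choose injections $\iota_j:V_j\to R$ with pairwise disjoint images, each of which is an embedding on every $H_i$ with $i\le j$.

For distinct $j_0,\dots,j_m\ge k$, pull $R$ back to $V_k\times\{0,\dots,m\}$ along $(v,i)\mapsto\iota_{j_i}(v)$. Only finitely many structures arise, because the profile is finite. Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$, and take the iterated limit $\lim_{j_0\to\mathcal U}\cdots\lim_{j_m\to\mathcal U}$.

These limits are compatible with deleting columns and with decreasing $k$. So they define templates $M_1\subseteq M_2\subseteq\cdots$ on the sets $V_k\times\mathbb N$. Each limit is attained with all $j_i$ arbitrarily large, and so is recurrent. Also $H_k$ embeds in $M_k$. Hence
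$$\operatorname{Rec}(R)=\bigcup_k\operatorname{Age}(M_k).$$

Suppose that $H\in\operatorname{Age}(M_{k+1})\setminus\operatorname{Age}(M_k)$, and put $h=|H|$. There are infinitely many disjoint copies of $H$ in $M_{k+1}$. By Theorem C, multiplication by $o_H$ is injective in the age algebra of $M_{k+1}$. Its image is supported on structures containing $H$, and none of these embeds in $M_k$. Therefore
$$\varphi_{M_{k+1}}(n+h)\ge\varphi_{M_{k+1}}(n)+\varphi_{M_k}(n+h).$$
Thus $\varphi_{M_k}(n)=\Omega(n^d)$ implies $\varphi_{M_{k+1}}(n)=\Omega(n^{d+1})$. Since $1\le\varphi_{M_k}\le\varphi_R$, the chain of ages has only finitely many strict steps. ∎

### 7.2. Pinned points

Let $R$ have domain $E$. An *embedding of $W\subseteq E$* means an embedding of the induced substructure into $R$. Call $x$ *pinned* if there is a finite $W\ni x$ whose embeddings send $x$ to only finitely many points. Let $P(R)$ be the set of pinned points.

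For finite $F\subseteq E$, define a structure $R_F$ on $E\setminus F$. Its relations are obtained from those of $R$ by substituting elements of $F$ for a proper, possibly empty, subset of the arguments. Isomorphisms between substructures of $R_F$ correspond to isomorphisms between substructures of $R$ that fix $F$ pointwise. In particular,
$$\varphi_{R_F}(n)\le(n+|F|)^{|F|}\varphi_R(n+|F|),$$
so passing to $R_F$ preserves polynomial boundedness.

**Lemma 7.4.**

1. *$P(R)$ is contained in the kernel of $R$.*
2. *If $F\subseteq P(R)$ is finite, then $P(R_F)\subseteq P(R)$.*
3. *If $H$ is not recurrent in $R$, then some finite subset of $P(R)$ meets every copy of $H$.*

*Proof.* Let $F\subseteq P(R)$ be finite. Choose a finite $W_0\supseteq F$ such that $O=\bigcup_\iota\iota(F)$ is finite, where $\iota$ ranges over the embeddings of $W_0$. Choose finitely many of these embeddings whose images of $F$ cover $O$, and let $W_1$ be the union of their images of $W_0$. Every embedding of $W_1$ maps $O$ into $O$, and so permutes it. Thus every copy of $W_1$ contains $F$. This proves part 1.

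For finite $W\supseteq W_1$, consider the set of permutations of $O$ induced by embeddings of $W$. It decreases as $W$ grows. After enlarging $W_1$, we may assume that it is a fixed set $\Gamma$. This set is closed under composition, so it is a group.

Suppose that $W_2$ shows $x$ to be pinned in $R_F$, with $m$ possible images. Any finitely many embeddings of $W_1\cup W_2$ that induce the same $\gamma\in\Gamma$ can be composed with a single embedding that induces $\gamma^{-1}$. The composites fix $F$, so they send $x$ to at most $m$ points. Hence $x$ has at most $m|\Gamma|$ images under embeddings of $W_1\cup W_2$. This proves part 2.

For part 3, call a set meeting all copies of $H$ a *transversal*, and let $\tau$ be the least size of one. Build a finite tree of sets with root $\emptyset$. At each node $U$ that is not a transversal, choose a copy $H_U$ of $H$ disjoint from $U$. If $|U|<\tau$, give $U$ the children $U\cup\{y\}$ for $y\in H_U$.

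Suppose that $|T|\le\tau$ and that $T$ meets every $H_U$. Descending the tree inside $T$ shows that $T$ is a node and a minimum transversal. So the union $O$ of all minimum transversals lies in the finite set $W=\bigcup_U H_U$.

Let $\iota$ be an embedding of $W$, and let $T$ be a minimum transversal. Then $\iota^{-1}(T)$ meets every $H_U$, so it too is a minimum transversal, and $T\subseteq\iota(O)$. Hence $\iota(O)=O$, and $O\subseteq P(R)$. ∎

Parts 2 and 3 give the following.

> **(†)** Let $F\subseteq P(R)$ be finite. Given finitely many structures that are not recurrent in $R_F$, there is a finite $F'$ with $F\subseteq F'\subseteq P(R)$ that meets all their copies in $R_F$.

### 7.3. Ages with finite kernel

Let $R$ have finite kernel and polynomially bounded profile. Then $F=P(R)$ is finite. By (†), every finite substructure of $R_F$ is recurrent. So $\operatorname{Age}(R_F)$ is tame by Lemma 7.3. Giving each point of $F$ a new row shows that $\operatorname{Age}(R)$ is tame.

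### 7.4. Ages in a finite signature

Let $R$ have finite signature, with arities at most $r$, and let $\varphi_R(n)=O(n^D)$.

*Step 1: a bound independent of the parameters.* Let $F\subseteq P(R)$ be finite. Choose a finite $W\supseteq F$ whose embeddings have only finitely many restrictions to $F$, say $c$. Let $H$ be the substructure of $R_F$ on $W\setminus F$.

Up to isomorphism, at most $c\,\varphi_R(n+|F|)$ of the $n$-element substructures $X$ of $R_F$ contain a copy of $H$. To see this, choose an isomorphism $\iota$ from $F\cup X$ to a fixed representative $Y\subseteq E$ of its type in $R$. The pair $(Y,\iota|_F)$ determines the type of $X$ in $R_F$, and $\iota|_F$ extends to an embedding of $W$.

Suppose that $f_1,\dots,f_t$ lie in the age algebra of $R_F$ and have algebraically independent images in $\bar S$. By Theorem C, the elements $o_Hf_1^{a_1}\cdots f_t^{a_t}$ with $\sum a_i\le n$ are linearly independent. By the preceding count, they lie in a space of dimension $O(n^{D+1})$. Hence $t\le D+1$.

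The elements $o_X$ with $X$ recurrent in $R_F$ have linearly independent images in the polynomial ring $\bar S$. By Lemma 4.1, $R_F$ therefore has at most $\binom{r+D+1}{r}$ recurrent structures of size at most $r$. This bound does not depend on $F$.

*Step 2: choosing the parameters.* The *type over $F$* of a tuple of distinct points outside $F$ is the isomorphism type of the enumerated substructure that it induces in $R_F$. Call the type recurrent if this substructure is recurrent. By Step 1, we can choose a finite $F_0\subseteq P(R)$ that maximizes the number of recurrent types of length at most $r$.

Let $F$ be finite with $F_0\subseteq F\subseteq P(R)$. Each recurrent type over $F_0$ extends to a recurrent type over $F$, by the pigeonhole principle applied to infinitely many disjoint realizations. By maximality, this extension is unique in lengths at most $r$.

By Lemmas 7.3 and 7.2, the class $\mathcal D=\operatorname{Rec}(R_{F_0})$ is tame and has finitely many bounds. Using (†) repeatedly, choose finite sets
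$$F_0\subseteq F_1\subseteq\dots\subseteq F_{r+2}\subseteq P(R)$$
with the following properties.

- Every finite substructure of $R_{F_0}$ outside $F_1$ belongs to $\mathcal D$.
- For $1\le i\le r+1$, every tuple of at most $r$ distinct points outside $F_{i+1}$ has a recurrent type over $F_i$.

For a tuple as in the second property, its type over $F_i$ is determined by its type over $F_0$.

*Step 3: tameness.* A tuple $\bar x$ of length at most $r$ in $E$ misses one of the $r+1$ layers $F_{i+1}\setminus F_i$, $1\le i\le r+1$. Its entries then lie in $F_i$ or outside $F_{i+1}$. Consequently the truth of $\rho(\bar x)$ is determined by:

- the positions and values of its entries in $F_{r+2}$;
- the equalities among its entries outside $F_1$, and the type of those entries over $F_0$.

Given a finite $X\subseteq E$, place $X\setminus F_1$ in a fixed template witnessing that $\mathcal D$ is tame. Put the points of $X\cap F_1$ in new rows. Refine the rows so that each point of $F_{r+2}$ carries its own name. The rows and the column pattern now determine both items above. Thus $\operatorname{Age}(R)$ is tame.

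### 7.5. Hereditary classes of bounded arity

We reduce to ages; compare [PT]. Let $\mathcal C$ have arities at most $r$ and polynomially bounded profile. It has finitely many members on the domains $\{1,\dots,m\}$ with $m\le r$. Two symbols of equal arity that agree on these members agree throughout $\mathcal C$. So we may assume that the signature is finite.

Suppose that $\mathcal C$ is not tame. The intersection of a chain of non-tame hereditary subclasses is not tame. Otherwise it would have finitely many bounds by Lemma 7.2, and some member of the chain would omit them all and so equal the intersection. By Zorn's lemma there is a minimal non-tame hereditary subclass $\mathcal C'$.

The class $\mathcal C'$ is not a union of two proper hereditary subclasses, since those are tame. Hence any two of its members embed in a third, and so it is an age, by Fraïssé's construction. This contradicts §7.4.

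Thus $\mathcal C$ is tame in both cases of Theorem A, and Lemma 7.1 gives Proposition 5.1. ∎
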